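\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,slashed}
\usepackage[margin=1.1in]{geometry}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\slashed{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\dv}{\dd v}
\newcommand{\dett}{{\det}_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}{Remark}[section]

\title[Super-Liouville determinants]{Sharp Onofri inequalities for super-Liouville determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the functional obtained from the super-Liouville action by integrating out the spinor as an anticommuting field. On the two-sphere we prove a sharp Onofri inequality for it, for every value of the mass~$\rho$. In spectral terms, among metrics of given area the round ones are the only maximizers of $\det(\D^2+\rho^2)/\det\D^2$. They are also the only minimizers of $\det(\rho^2-\Delta)/\det'(-\Delta)$. These two families of inequalities join Onofri's inequality to the logarithmic Sobolev and the logarithmic Hardy--Littlewood--Sobolev inequalities. In positive genus we find the optimal threshold for boundedness from below, and obtain minimizers under it.
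\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed oriented surface of constant Gaussian curvature $K_g$. A conformal metric $g_u=e^{2u}g$ has constant curvature $\lambda$ exactly when $u$ solves the Liouville equation
\[
 -\Delta u+K_g=\lambda e^{2u}.
\]
At fixed area, the solutions are the critical points of
\[
 L(u):=\int_M\big(|\nabla u|^2+2K_gu\big)\dv_g
 \qquad\text{on}\qquad
 \A:=\Big\{u\in H^1(M)\ \Big|\ \int_Me^{2u}\dv_g=\vol(M,g)\Big\}.
\]
On the unit sphere the basic fact about $L$ is Onofri's inequality~\cite{onofri}: $L\ge0$ on $\A$, with equality only when $g_u$ is round. It has a spectral meaning. Denote by $\Delta_u$ and $\D_u$ the Laplace and Dirac operators of $g_u$, and assume that there are no harmonic spinors. For smooth $u\in\A$ the zeta-regularized determinants satisfy Polyakov's formulas
\begin{equation}\label{eq:polyakov}
 \log\frac{\det\D_u^2}{\det\D^2}=\frac{L(u)}{12\pi},\qquad
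 \log\frac{\det'(-\Delta_u)}{\det'(-\Delta)}=-\frac{L(u)}{12\pi},
\end{equation}
see~\cite{ops,branson}.

\medskip

The supersymmetric version of Liouville theory couples $u$ to a spinor $\psi$. Its analytic study began with Jost, Wang and Zhou~\cite{jwz}. Jevnikar, Malchiodi and Wu~\cite{jmw} found critical points with $\psi\neq0$ of
\[
 J_\rho(u,\psi)=L(u)+\int_M\Big(e^{2u}+2\big\langle(\D-\rho e^u)\psi,\psi\big\rangle\Big)\dv_g
\]
in genus larger than one, and they singled out the sphere as a harder case. For later results on the sphere see~\cite{jmw2,hanzhou}. In these works $\psi$ is a commuting field. The action is then unbounded from above and from below, and it obeys no inequality of Onofri type.

In the field theory, however, $\psi$ anticommutes, and the Euclidean mass term carries $i\rho$ in place of $\rho$. Integration over $\psi$ replaces the indefinite quadratic form by a multiple of
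\[
 \log\det(\D_u^2+\rho^2).
\]
For $\rho\neq0$ this is a nonlocal functional of $u$, with no closed expression like~\eqref{eq:polyakov}. Together with its scalar partner $\log\det(\rho^2-\Delta_u)$, it has been studied mainly through expansions at small mass~\cite{fkz,ble}. Our main result is a sharp global inequality for both functionals, at every mass.

\begin{thm}\label{thm:main}
Let $(M,g)$ be the unit sphere and let $\rho>0$. For every smooth $u\in\A$,
\begin{align}
 \log\frac{\det(\D_u^2+\rho^2)}{\det(\D^2+\rho^2)}&\le\frac1{12\pi}\int_{S^2}\big(|\nabla u|^2+2u\big)\dv_g,\label{eq:F}\\
 -\log\frac{\det(\rho^2-\Delta_u)}{\det(\rho^2-\Delta)}&\le\frac1{12\pi}\int_{S^2}\big(|\nabla u|^2+2u\big)\dv_g.\label{eq:B}
\end{align}
In each case equality holds if and only if $g_u$ is round, and the constant $\frac1{12\pi}$ cannot be lowered.
\end{thm}

By uniformization the theorem covers all metrics of area $4\pi$ on $S^2$. It can be stated without regularization. Let $\mu_j(u)$ and $\nu_j(u)$, $j\ge1$, be the positive eigenvalues of $\D_u^2$ and $-\Delta_u$, in increasing order and with multiplicity. The series
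\begin{equation}\label{eq:PQ}
 P_\rho(u):=\sum_{j\ge1}\log\frac{1+\rho^2/\mu_j(u)}{1+\rho^2/\mu_j(0)},\qquad
 Q_\rho(u):=\sum_{j\ge1}\log\frac{1+\rho^2/\nu_j(u)}{1+\rho^2/\nu_j(0)}
\end{equation}
converge absolutely, and \eqref{eq:F}, \eqref{eq:B} are equivalent to
\begin{equation}\label{eq:main}
 P_\rho(u)\le0\le Q_\rho(u).
\end{equation}
As $\rho\to\infty$ both inequalities become Onofri's. Now divide by $\rho^2$ and let $\rho\to0$. The first becomes Beckner's logarithmic Sobolev inequality~\cite{beckner97}, and the second becomes the logarithmic Hardy--Littlewood--Sobolev inequality~\cite{carlenloss,beckner93}, in the spectral form found by Morpurgo~\cite{morpurgo1}. Integrating in $\rho$, we also solve the extremal problem for the two spectral zeta functions on the whole interval between $0$ and their pole.

\begin{cor}\label{cor}
Let $0<s<1$. Among the metrics of area $4\pi$ on $S^2$, the round ones are the only maximizers of $\zeta_{\D^2}(s)$ and the only minimizers of $\zeta_{-\Delta}(s)$.
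\end{cor}

On a general surface we consider, for $\beta\ge0$, the effective super-Liouville functional
\[
 I_\beta(u):=L(u)-12\pi\beta\,\log\frac{\det(\D_u^2+\rho^2)}{\det(\D^2+\rho^2)},\qquad u\in\A.
\]
Its Euler--Lagrange equation is
\begin{equation}\label{eq:EL}\tag{EL}
 (1-\beta)(-\Delta u+K_g)=\lambda e^{2u}+12\pi\beta\rho^2e^{2u}m_u,\qquad\lambda\in\R.
\end{equation}
Here $m_u$, defined in~\eqref{eq:mu}, is the renormalized value of $\sum_j|\psi_j|^2/(\mu_j+\rho^2)$, where $(\psi_j)$ is an orthonormal basis of eigenspinors of $g_u$. Thus all the modes of the Dirac operator take the place of the single spinor in~\cite{jwz,jmw}.

\begin{thm}\label{thm:genus}
Let $M$ be a closed spin surface with $\ker\D=\{0\}$, and let $\rho>0$. Then $I_\beta$ extends continuously to $\A$, and it is bounded from below if and only if $\beta\le1$. For $\beta<1$ it has a minimizer, which is of class $C^1$ and solves~\eqref{eq:EL}. On the sphere, for $\beta\le1$, the smooth minimizers are exactly the $u$ for which $g_u$ is round.
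\end{thm}

To our knowledge, \eqref{eq:main} was known only in the limits $\rho\to0$ and $\rho\to\infty$. The closest earlier results concern heat traces. Morpurgo~\cite{morpurgo2} showed that the round metric is a local minimizer of $\Tr e^{t\Delta}$. Fischetti, Wallis and Wiseman~\cite{fww} gave perturbative and numerical evidence that it is a global extremizer of both $\Tr e^{t\Delta}$ and $\Tr e^{-t\D^2}$. Theorem~\ref{thm:main} proves these expected global inequalities after integration against $(1-e^{-t\rho^2})\dd t/t$, for every $\rho$; see~\eqref{eq:heat}. For sharp trace inequalities obtained by rearrangement see~\cite{morpurgo3}. For sharp bounds on individual Dirac eigenvalues see~\cite{baer,kmp,martynyuk}.

\begin{rmk}
We do not prove the heat trace inequalities for each fixed $t$. We classify the minimizers of $I_\beta$ on the sphere, but not all solutions of~\eqref{eq:EL}, and we obtain no new critical points of $J_\rho$. The inequalities of Onofri, Aubin and Beckner are used in our proof, where they provide compactness.
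\end{rmk}

The main difficulty is that the determinants are neither local nor explicit, and the Green function of $\D$ has no sign, so that rearrangement does not apply. We use instead reflection positivity, in the sense of Osterwalder and Schrader~\cite{os}, across the circles which bisect the area. The use of such circles for conformally invariant inequalities is due to Frank and Lieb~\cite{franklieb}. It requires an extremal function, and to produce one we subtract $\eta L(u)$ with $\eta>0$ small. This penalization is conformally invariant, it is additive under reflection, and it forces maximizers to be of class $C^1$. Following an idea of Lopes~\cite{lopes}, we apply this regularity to the reflected maximizers. We find that every bisecting circle is a geodesic, and this characterizes round metrics.

Section~2 collects the facts we need on Green functions, conformal inequalities and determinants. Section~3 contains the penalization argument in abstract form. We apply it to the Dirac operator in Section~4 and to the Laplacian in Section~5. The proofs of the main results are completed in Section~6.

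\section{Preliminaries}

Integrals are taken with respect to $\dv_g$ unless another measure is shown, and $d$ is the distance of $g$. Constants may depend on $(M,g)$, on the spin structure and on $\rho$. For the Schatten classes $\mathcal S_p$ and the determinant $\dett(1+T)=\det((1+T)e^{-T})$, which is continuous on $\mathcal S_2$, we refer to~\cite{simon}.

\subsection{Spinors and the Green function}
We regard the spinor bundle as a complex bundle of rank two. Let $G(x,y)$ be the kernel of $\D^{-1}$. By conformal covariance (see~\cite{ginoux}), the kernel of $\D_u^{-1}$ with respect to $\dv_{g_u}$ is
\begin{equation}\label{eq:cov}
 e^{-u(x)/2}\,G(x,y)\,e^{-u(y)/2}.
\end{equation}
On the Euclidean plane the Green function is $iC(x,y)$, where
\begin{equation}\label{eq:C}
 C(x,y)=\frac1{2\pi}\,\frac{(x_1-y_1)\sigma_1+(x_2-y_2)\sigma_2}{|x-y|^2}
\end{equation}
and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. In an isothermal chart $G$ is obtained from $iC$ by the rule~\eqref{eq:cov}, up to a smooth term. This term vanishes on the sphere in stereographic coordinates. Hence, in the Hilbert--Schmidt norm of the fibers,
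\begin{equation}\label{eq:k}
 k(x,y):=|G(x,y)|^2=\frac1{2\pi^2d(x,y)^2}+O\big(d(x,y)^{-1}\big),
\end{equation}
and $k(x,y)=(2\pi^2|x-y|^2)^{-1}$ on $S^2\subset\R^3$. We set
\[
 a_g(x):=\lim_{\varepsilon\to0}\Big(\int_{d(x,y)>\varepsilon}k(x,y)\dd y-\frac1\pi\log\frac1\varepsilon\Big),\qquad
 \HH V(x):=\int_Mk(x,y)\big(V(x)-V(y)\big)\dd y.
\]
The function $a_g$ is bounded, and it is constant on the round sphere. The same definition applies to $g_u$. Since $d_{g_u}(x,y)\sim e^{u(x)}d(x,y)$ as $y\to x$, formula~\eqref{eq:cov} gives
\begin{equation}\label{eq:au}
 a_{g_u}=a_g+\frac u\pi-e^{-u}\HH(e^u).
\end{equation}

\subsection{Conformally invariant inequalities}
A conformal map $\phi$ of $S^2$ acts on $\A$ by $g_u\mapsto\phi^*g_u$, and this action preserves $L$. Every orbit contains a \emph{centered} function, that is, one with $\int x\,e^{2u}=0$ in $\R^3$; see~\cite{onofri,ops}. Onofri's inequality for arbitrary $u\in H^1(S^2)$ reads
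\[
 \log\fint e^{2u}\le\fint|\nabla u|^2+2\fint u .
\]
By Aubin's theorem~\cite{aubin}, for centered $u$ the gradient term can be multiplied by $\frac34$, at the price of an additive constant. Together with Jensen's inequality this shows that centered functions in $\A$ satisfy
\begin{equation}\label{eq:aubin}
 -\frac34\int|\nabla u|^2-C\le2\int u\le0,\qquad\text{so that}\qquad L(u)\ge\frac14\int|\nabla u|^2-C.
\end{equation}
We also need Beckner's inequality~\cite{beckner97}, see also~\cite{fkt}:
\begin{equation}\label{eq:beckner}
 \iint_{S^2\times S^2}\frac{(V(x)-V(y))^2}{|x-y|^2}\ \ge\ 2\pi\int_{S^2}V^2\log\frac{V^2}{\fint V^2}.
\end{equation}
Finally, suppose that $u_n\rightharpoonup u$ in $H^1(M)$. By the Moser--Trudinger inequality, $e^{u_n}$ is bounded in $W^{1,p}$ for all $p<2$. Therefore $e^{u_n}\to e^u$ strongly in $H^{1/4}$ and in every $L^q$ with $q<\infty$.

\subsection{Determinants and traces}
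Let $u\in\A$ be smooth. Let $A_u$ be either $\D_u^2$ or $z-\Delta_u$ with $z\ge0$. It acts on a bundle of rank $r=2$ or $r=1$ respectively, and we call its eigenvalues $\alpha_j(u)$. Weyl's law with remainder~\cite{hormander} gives $\alpha_j(u)=cj+O(\sqrt j)$, where $c$ depends only on $r$ and on the area. So the series~\eqref{eq:PQ} converge absolutely. Moreover, in
\[
 \Theta(t):=\sum_j\big(e^{-t\alpha_j(u)}-e^{-t\alpha_j(0)}\big)
\]
the absolute values of the terms add up to at most $C_ut^{-1/2}e^{-c_ut}$, with $c_u>0$. The first two heat coefficients depend only on the area and the topology, so $\Theta(t)=O(t)$ as $t\to0$. It follows that
\begin{equation}\label{eq:zeta}
 \zeta_{A_u}(s)-\zeta_{A_0}(s)=\frac1{\Gamma(s)}\int_0^\infty\Theta(t)\,t^{s-1}\dd t\qquad(s>-1),
\end{equation}
and similarly $\log\det(A_u+\rho^2)-\log\det(A_0+\rho^2)=-\int_0^\infty e^{-t\rho^2}\Theta(t)\dd t/t$. For $A_u=\D_u^2$, Fubini's theorem and~\eqref{eq:polyakov} now give
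\begin{equation}\label{eq:heat}
 P_\rho(u)=\int_0^\infty\big(1-e^{-t\rho^2}\big)\Theta(t)\,\frac{\dd t}t
 =\log\frac{\det(\D_u^2+\rho^2)}{\det(\D^2+\rho^2)}-\frac{L(u)}{12\pi}.
\end{equation}
For $A_u=-\Delta_u$ the same formula holds for $Q_\rho$, with $+L(u)/12\pi$ as the last term. This proves that~\eqref{eq:main} is equivalent to~\eqref{eq:F} and~\eqref{eq:B}.

The next lemma is a form of the known relation between regularized traces and regular parts of Green functions, compare~\cite{morpurgo1,steiner}. We identify nearby fibers by parallel transport.

\begin{lemma}\label{lem:trace}
Suppose that $A_u$ is invertible, and put
\[
 m(A_u;x):=\lim_{y\to x}\Big(\tr A_u^{-1}(x,y)+\frac r{2\pi}\log d_{g_u}(x,y)\Big).
\]
Then
\[
 \sum_j\Big(\frac1{\alpha_j(u)}-\frac1{\alpha_j(0)}\Big)=\int_M m(A_u;\cdot)\dv_{g_u}-\int_M m(A_0;\cdot)\dv_g.
\]
Moreover $m(\D_u^2;\cdot)=a_{g_u}$.
\end{lemma}

\begin{proof}
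For $0<t\le1$ we have $\tr e^{-tA_u}(x,y)=\frac r{4\pi t}\exp(-d_{g_u}(x,y)^2/4t)+O(1)$. We integrate this over $(0,\tau)$, subtract the result from $\tr A_u^{-1}(x,y)$, and let $y\to x$. This yields
\[
 \int_\tau^\infty\tr e^{-tA_u}(x,x)\dd t=m(A_u;x)-\frac r{4\pi}(\log\tau+c_0)+O(\tau)
\]
with a universal constant $c_0$. Now integrate over $M$, subtract the same identity for $u=0$, and let $\tau\to0$. The areas are equal, so the first claim follows.

For the second claim we work in the metric $g_u$, in normal coordinates centered at $x$. We have $\tr\D_u^{-2}(x,y)=\int\langle\D_u^{-1}(w,x),\D_u^{-1}(w,y)\rangle\dd w$. As $y\to x$, the integral over $\{|w|>\varepsilon\}$ tends to the truncated integral in the definition of $a_{g_u}(x)$. By~\eqref{eq:C}, the remaining part equals
\[
 \frac1{2\pi^2}\int_{|w|<\varepsilon}\frac{w\cdot(w-y)}{|w|^2|w-y|^2}\dd w+O(\varepsilon)=\frac1\pi\log\frac\varepsilon{|y|}+O(\varepsilon).
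\]
Here we computed the flux of $(w-y)/|w-y|^2$ through the circles centered at $0$. It remains to let $\varepsilon\to0$.
\end{proof}

\section{Reflections and a penalized problem}

In this section $M=S^2\subset\R^3$. For a function $u$, we denote by $u_+$ and $u_-$ the functions which are even in $x_3$ and agree with $u$ on the upper and on the lower hemisphere respectively. A circle \emph{bisects} $g_u$ if its two sides have the same $g_u$-area.

\subsection{A characterization of round metrics}
For $u\in C^1$ we call a circle a \emph{geodesic} of $g_u$ if its geodesic curvature $e^{-u}(\kappa_g+\p_nu)$ vanishes. This notion is invariant under conformal maps.

\begin{lemma}\label{lem:round}
Let $u\in C^1(S^2)$. If every circle bisecting $g_u$ is a geodesic of $g_u$, then $g_u$ is round.
\end{lemma}

\begin{proof}
Consider the boundary of the cap $\{\xi\cdot x>c\}$, where $|\xi|=1$ and $|c|<1$. Its curvature is $\kappa_g=c/\sqrt{1-c^2}$ and its outer normal is $n=-(\xi-cx)/\sqrt{1-c^2}$. So the condition $\kappa_g+\p_nu=0$ at $x$ reads $\xi\cdot(x-\nabla u(x))=0$. This says that the plane of the circle contains the line
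\[
 \ell_x:=x+\R\,\big(x-\nabla u(x)\big).
\]
Given $x\neq y$, rotate a plane about the chord $xy$. Half a turn exchanges its two sides, so some circle through $x$ and $y$ bisects $g_u$. Hence any two of the lines $\ell_x$ are coplanar, and they meet in $\R P^3$.

Pairwise intersecting lines in $\R P^3$ either lie in one plane or pass through one point. The first case is excluded because $x\in\ell_x$ for every $x\in S^2$. If $[q:q_0]$ is the common point, then $q-q_0x$ is a multiple of $x-\nabla u(x)$. Comparing normal components we get
\[
 q-q_0x=(q\cdot x-q_0)\big(x-\nabla u(x)\big).
\]
The tangential part of this identity is $\nabla\big((q\cdot x-q_0)e^u\big)=0$. As $(q,q_0)\neq0$, we conclude that $e^{-u}$ is the restriction of an affine function. Such conformal factors give round metrics.
\end{proof}

\subsection{The penalized problem}

\begin{prop}\label{prop:principle}
Let $\Phi\colon H^1(S^2)\to\R$ satisfy $\Phi(0)=0$ and the following conditions.
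\begin{enumerate}
 \item[(a)] On $\A$, the functional $\Phi$ is conformally invariant and sequentially weakly continuous.
 \item[(b)] For each $\varepsilon>0$ there is $C_\varepsilon$ such that $\Phi(u)\le\varepsilon\int|\nabla u|^2+C_\varepsilon$ on $\A$.
 \item[(c)] For $u\in\A$ and each finite-dimensional space $E$ of smooth functions, $\Phi$ is of class $C^1$ on $u+E$. Its derivative at $u$ is $\varphi\mapsto\int\Phi'(u)\varphi$, for a function $\Phi'(u)\in L^3$.
 \item[(d)] If $u\in\A$ and the equator bisects $g_u$, then $2\Phi(u)\le\Phi(u_+)+\Phi(u_-)$.
\end{enumerate}
Then $\Phi\le0$ on $\A$. Suppose in addition that the following holds.
\begin{enumerate}
 \item[(e)] If $v$ is smooth, $v_+\in\A$ and $\Phi'(v_+)$ is a constant multiple of $e^{2v_+}$, then $\p_nv=0$ on the equator.
\end{enumerate}
Then a smooth $u\in\A$ satisfies $\Phi(u)=0$ if and only if $g_u$ is round.
\end{prop}

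\begin{proof}
Fix $\eta>0$ and consider $\Phi-\eta L$ on $\A$. By conformal invariance there is a maximizing sequence of centered functions. It is bounded in $H^1$, by~\eqref{eq:aubin} and by (b) with $\varepsilon=\eta/8$. The set $\A$ is sequentially weakly closed and $L$ is weakly lower semicontinuous. So (a) provides a maximizer $u$.

By (c), every maximizer $w$ solves
\[
 2\eta(1-\Delta w)=\Phi'(w)+\lambda e^{2w}
\]
for some $\lambda\in\R$. Thus every maximizer lies in $W^{2,3}\subset C^1$.

Take a circle which bisects $g_u$, and move it to the equator by a conformal map. This turns $u$ into another maximizer $v$. We have $v_\pm\in\A$ and $2L(v)=L(v_+)+L(v_-)$. By (d), both $v_+$ and $v_-$ are maximizers. In particular $v_+\in C^1$, which forces $\p_nv=0$ on the equator. So the equator is a geodesic of $g_v$, and the original circle is a geodesic of $g_u$.

By Lemma~\ref{lem:round}, $u$ lies in the conformal orbit of $0$. Therefore $\Phi-\eta L\le0$ on $\A$, and letting $\eta\to0$ gives $\Phi\le0$.

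Now let $u\in\A$ be smooth with $\Phi(u)=0$, and define $v$ as above. By (d), $v_+$ maximizes $\Phi$ on $\A$, so $\Phi'(v_+)$ is a multiple of $e^{2v_+}$. By (e) the equator is a geodesic of $g_v$, and Lemma~\ref{lem:round} applies again. The converse follows from (a).
\end{proof}

\section{The spinorial determinant}

We now verify conditions (a)--(e) for $P_\rho$. In the first two subsections $M$ is any closed spin surface with $\ker\D=\{0\}$.

\subsection{Extension to rough metrics}
Let $\X:=\{V\in H^{1/4}(M)\cap L^4(M)\mid V\ge0\}$. For $V\in\X$ we set
\[
 T_V:=V^{1/2}\D^{-1}V^{1/2}.
\]
If the kernel of an operator $T$ is bounded by $h(x)h'(y)/d(x,y)$, then
\begin{equation}\label{eq:S4}
 \|T\|_{\mathcal S_4}^4\le C\int_{M^4}\frac{h(x_1)^2h'(x_2)^2h(x_3)^2h'(x_4)^2}{d(x_1,x_2)\,d(x_2,x_3)\,d(x_3,x_4)\,d(x_4,x_1)}\le C\|h\|_{L^8}^4\|h'\|_{L^8}^4.
\end{equation}
The second step is H\"older's inequality for the measure on $M^4$ defined by the denominator, whose four marginals have bounded densities. Hence $V\mapsto T_V$ is continuous from $\X$ to $\mathcal S_4$. It follows that the functionals
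\begin{align*}
 R(V)&:=-\frac12\iint k(x,y)\big(V(x)-V(y)\big)^2+\int\Big(a_g+\frac1\pi\log V\Big)V^2,\\
 F(V)&:=\log\dett(1+T_V^2)+R(V)
\end{align*}
are continuous on $\X$.

\begin{lemma}\label{lem:ext}
For smooth $u\in\A$ we have $P_\rho(u)=F(\rho e^u)-F(\rho)$. The right-hand side is sequentially weakly continuous on $H^1(M)$ and bounded from above on $\A$.
\end{lemma}

\begin{proof}
By~\eqref{eq:cov}, the eigenvalues of $T_{\rho e^u}^2$ are $\rho^2/\mu_j(u)$. By Lemma~\ref{lem:trace} and~\eqref{eq:au},
\[
 \rho^2\sum_j\Big(\frac1{\mu_j(u)}-\frac1{\mu_j(0)}\Big)=\rho^2\big(R(e^u)-R(1)\big)=R(\rho e^u)-R(\rho),
\]
where the last step uses $u\in\A$. The identity follows by writing $\log(1+x)=(\log(1+x)-x)+x$ in~\eqref{eq:PQ}. The continuity follows from the last remark of Subsection~2.2.

Since $\log\dett(1+T_V^2)\le0$, it remains to bound $R(V)$ from above in terms of $\|V\|_{L^2}$, and we may take $V$ smooth. On the sphere this is~\eqref{eq:beckner}. In general we write
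\[
 R(V)=\lim_{\varepsilon\to0}\Big(\iint_{d>\varepsilon}k(x,y)V(x)V(y)-\frac1\pi\log\frac1\varepsilon\int V^2\Big)+\frac1\pi\int V^2\log V.
\]
Choose smooth functions $\chi_i\ge0$, supported in small discs, with $\sum_i\chi_i^2=1$. Then $1-\sum_i\chi_i(x)\chi_i(y)=O(d(x,y)^2)$, and so
\[
 R(V)=\sum_iR(\chi_iV)+O\big(\|V\|_{L^2}^2\big).
\]
Embed the $i$-th disc conformally in the sphere, so that the round metric becomes $\omega_i^2g$. The last formula for $R$ and~\eqref{eq:k} give $R(\chi_iV)=R_{S^2}(\chi_iV/\omega_i)+O(\|V\|_{L^2}^2)$. We conclude again by~\eqref{eq:beckner}.
\end{proof}

From now on $P_\rho(u)$ stands for $F(\rho e^u)-F(\rho)$, for any $u\in H^1(M)$. On smooth elements of $\A$ it depends only on the spectrum. By density it is conformally invariant on $\A$ when $M=S^2$. So (a) and (b) hold.

\subsection{The first variation}
Let $V=\rho e^u$ and $T=T_V$. We define
\[
 b_V(x):=\big\|(1+T^2)^{-1/2}\,V^{1/2}\,\D^{-1}\big(VG(\cdot,x)\big)\big\|_{L^2}^2.
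\]
Thus $Vb_V$ is the fiberwise trace, on the diagonal, of the kernel of $T^4(1+T^2)^{-1}$. We also set
\begin{equation}\label{eq:mu}
 m_u:=a_g+\frac u\pi-\frac{\HH V+b_V}V.
\end{equation}
For smooth $u$ this is the regular part of the Green function of $\D_u^2+\rho^2$. This follows from Lemma~\ref{lem:trace}, from~\eqref{eq:au}, and from the identity $(\D_u^2+\rho^2)^{-1}=\D_u^{-2}-\rho^2\D_u^{-4}(1+\rho^2\D_u^{-2})^{-1}$.

\begin{lemma}\label{lem:var}
The functional $P_\rho$ satisfies \textup{(c)}, with $P_\rho'(u)=2V^2(m_u+c_\rho)$ for a constant $c_\rho$.
\end{lemma}

\begin{proof}
For smooth $\varphi$ we have $T_{Ve^{\varphi}}=e^{\varphi/2}Te^{\varphi/2}$, which depends smoothly on $\varphi$ as an element of $\mathcal S_4$. The function $f(x)=\log(1+x^2)-x^2$ satisfies $xf'(x)=-2x^4/(1+x^2)$. So the derivative of $\log\dett(1+T^2)=\Tr f(T)$ in the direction $\varphi$ is
\[
 \Tr\big(\varphi\,Tf'(T)\big)=-2\int\varphi\,Vb_V.
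\]
The derivative of $R$ is $\int\varphi\big(-2V\HH V+2a_gV^2+\frac2\pi V^2\log V+\frac1\pi V^2\big)$. This gives the formula for $P_\rho'$.

To see that $P_\rho'(u)\in L^3$, recall that $V\in L^q$ for all $q<\infty$. Then $VG(\cdot,x)$ is bounded in $L^{3/2}$ uniformly in $x$, and $\D^{-1}$ maps $L^{3/2}$ to $L^6$. Hence $b_V$ is bounded. Moreover $V\in W^{1,7/4}\subset W^{1/4,4}$, and H\"older's inequality gives
\[
 \int|\HH V|^4\le C\iint\frac{|V(x)-V(y)|^4}{d(x,y)^3}<\infty.\qedhere
\]
\end{proof}

\subsection{Reflection positivity}
We return to the sphere. The following lemma implies (d).

\begin{lemma}\label{lem:RP}
For every $V\in\X$ we have $2F(V)\le F(V_+)+F(V_-)$.
\end{lemma}

\begin{proof}
Since $\frac14<\frac12$, the maps $V\mapsto V_\pm$ are continuous on $\X$, and smooth functions vanishing near the equator are dense in $\X$. So we may assume that $V$ is such a function.

Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Let $T_{V,\varepsilon}$ be obtained by multiplying the kernel of $T_V$ by $\chi(d(x,y)/\varepsilon)$. This operator is self-adjoint and of trace class. It converges to $T_V$ in $\mathcal S_4$, by dominated convergence in~\eqref{eq:S4}. By rotational invariance,
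\[
 \Tr T_{V,\varepsilon}^2=c_\varepsilon\int V^2-\frac12\iint\chi(d/\varepsilon)^2\,k(x,y)\big(V(x)-V(y)\big)^2
\]
for a constant $c_\varepsilon$. Hence
\[
 F(V)=\lim_{\varepsilon\to0}\Big(\log\det(1+T_{V,\varepsilon}^2)-c_\varepsilon\int V^2\Big)+\int\Big(a_g+\frac1\pi\log V\Big)V^2.
\]
Each of the two integrals is the average of its values at $V_+$ and $V_-$. So it suffices to prove the inequality for $\log\det(1+T_{V,\varepsilon}^2)$, with $\varepsilon$ small.

We project stereographically from a point of the equator, so that the reflection becomes $x\mapsto\bar x=(x_1,-x_2)$. Put $\widetilde V=2V/(1+|x|^2)$. Let $X$ and $Y$ be the restrictions of $\widetilde V(x)$ and $\widetilde V(\bar x)$ to the upper half-plane. They are supported in a compact subset $\Omega$ of it. Let $C_\varepsilon$ be the kernel~\eqref{eq:C} multiplied by the same cut-off as before. Then $T_{V,\varepsilon}$ is unitarily equivalent to $i\widetilde V^{1/2}C_\varepsilon\widetilde V^{1/2}$, and
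\[
 \det(1+T_{V,\varepsilon}^2)=|\delta(X,Y)|^2,\qquad\text{where}\quad\delta(X,Y):=\det(1+C_\varepsilon\widetilde V).
\]
The functions $V_+$ and $V_-$ correspond to the pairs $(X,X)$ and $(Y,Y)$. We therefore have to show that
\begin{equation}\label{eq:CS}
 |\delta(X,Y)|^2\le\delta(X,X)\,\delta(Y,Y).
\end{equation}

Consider the unitary involution $\theta f(x)=\sigma_2f(\bar x)$. It satisfies $\theta C_\varepsilon\theta=-C_\varepsilon=C_\varepsilon^*$. Let $S$ and $N$ be the compressions of $C_\varepsilon$ and $C_\varepsilon\theta$ to $L^2(\Omega,\mathbb C^2)$. Both are of trace class, and $S^*=-S$. For small $\varepsilon$ the cut-off does not affect $N$, whose kernel is
\[
 \frac1{2\pi}\,\frac{(x_2+y_2)+i\sigma_3(x_1-y_1)}{|x-\bar y|^2}=\frac1{2\pi}\int_0^\infty e^{-p(x_2+y_2)+ip\sigma_3(x_1-y_1)}\dd p.
\]
Hence $N\ge0$. If we identify the functions on the mirror image of $\Omega$ with $L^2(\Omega,\mathbb C^2)$ by means of $\theta$, we find
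\[
 \delta(X,Y)=\det\begin{pmatrix}1+SX&NY\\-NX&1-SY\end{pmatrix}.
\]
The operator $X^{1/2}SX^{1/2}$ is skew-adjoint, so $1\pm SX$ is invertible, and the same holds for $Y$. Define
\[
 Z_X:=N^{1/2}X(1+SX)^{-1}N^{1/2},\qquad\text{so that}\qquad Z_Y^*=N^{1/2}Y(1-SY)^{-1}N^{1/2}.
\]
Schur's formula and the cyclicity of the determinant give
\[
 \delta(X,Y)=\det(1+SX)\ \overline{\det(1+SY)}\ \det(1+Z_Y^*Z_X).
\]
Finally, $\det(1+Z_Y^*Z_X)=\sum_{n\ge0}\Tr\big((\Lambda^nZ_Y)^*\Lambda^nZ_X\big)$ is a scalar product. So~\eqref{eq:CS} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Critical points have no corners}

\begin{lemma}\label{lem:corner}
The functional $P_\rho$ satisfies \textup{(e)}.
\end{lemma}

\begin{proof}
The function $V=\rho e^{v_+}$ is positive, Lipschitz, and smooth on each closed hemisphere. By Lemma~\ref{lem:var} there is a constant $c$ with
\begin{equation}\label{eq:crit}
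 \HH V=cV+\frac1\pi V\log V-b_V=:f.
\end{equation}
We claim that $f$ is Lipschitz. By the definition of $b_V$ and the bounds in the proof of Lemma~\ref{lem:var}, the map $V\mapsto b_V$ is Lipschitz from $L^\infty$ to $L^\infty$ on functions lying between two positive constants. This map commutes with rotations $\mathcal R$. Thus $\|b_V\circ\mathcal R-b_V\|_\infty\le C\|V\circ\mathcal R-V\|_\infty$, which proves the claim.

Suppose that $\p_nv(x_0)\neq0$ at a point $x_0$ of the equator. Let $\mathcal R_h$ be the rotation by a small angle $h>0$ which moves $x_0$ along its meridian, and put
\[
 w:=V\circ\mathcal R_h+V\circ\mathcal R_{-h}-2V.
\]
Then $|w(x_0)|\ge c_1h$ for some $c_1>0$, while $|w|\le Ch^2$ outside the strip $\Sigma=\{|x_3|\le2h\}$. The operator $\HH$ commutes with rotations, so~\eqref{eq:crit} gives $|\HH w|\le Ch$.

Let $x$ be a maximum point of $|w|$. For small $h$ it lies in $\Sigma$. Replacing $w$ by $-w$ if necessary, we assume that $w(x)>0$. Then
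\[
 \HH w(x)\ge(c_1h-Ch^2)\int_{S^2\setminus\Sigma}k(x,y)\dd y\ge c_2\,h\log\frac1h
\]
with $c_2>0$. This is a contradiction for small $h$.
\end{proof}

By Proposition~\ref{prop:principle} we have proved the following.

\begin{prop}\label{prop:P}
On the sphere $P_\rho\le0$ on $\A$. For smooth $u\in\A$, equality holds if and only if $g_u$ is round.
\end{prop}

\section{The scalar determinant}

Here $M=S^2$. Let $W>0$ belong to $L^q$ for all $q<\infty$. We write $\Gamma_W=(W-\Delta)^{-1}$ and $\Gamma=(1-\Delta)^{-1}$, and we set
\[
 E(W):=\log\dett\big(1+\Gamma^{1/2}(W-1)\Gamma^{1/2}\big),\qquad B(W):=E(W)+\fint W\log W.
\]
The kernel of $\Gamma$ has a logarithmic singularity, so these functionals are continuous in the $L^2$ norm. The derivative of $E$ is $\varphi\mapsto\int r_W\varphi$, where $r_W$ is the kernel of $\Gamma_W-\Gamma$ on the diagonal. By the resolvent identity,
\begin{equation}\label{eq:r}
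 r_W(x)=-\int(W-1)\,\Gamma(\cdot,x)^2+\big\langle(W-1)\Gamma(\cdot,x),\ \Gamma_W\big((W-1)\Gamma(\cdot,x)\big)\big\rangle_{L^2}.
\end{equation}
In particular $r_W$ is bounded.

\begin{lemma}\label{lem:Q}
For smooth $u\in\A$ we have $Q_\rho(u)=B(\rho^2e^{2u})-B(\rho^2)$.
\end{lemma}

\begin{proof}
Put $z=\rho^2$ and $U=e^{2u}$. The Green function of $z-\Delta_u$ is $\Gamma_{zU}(x,y)$. Its regular part in the metric $g_u$ is $r_{zU}+\frac u{2\pi}$ plus a universal constant. So Lemma~\ref{lem:trace} shows that both sides have the same derivative in $z$, namely
\[
 \int U\Big(r_{zU}+\frac u{2\pi}\Big)-\int r_z.
\]
As $z\to0$ the left-hand side tends to $0$. The kernel of $1-\Gamma$ consists of the constants, so first order perturbation theory gives $e^{E(zU)}=cz\fint U+O(z^2)$, with $c>0$ independent of $U$. As $\fint U=1$, the right-hand side tends to $0$ as well.
\end{proof}

\begin{prop}\label{prop:Q}
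For smooth $u\in\A$ we have $Q_\rho(u)\ge0$, with equality if and only if $g_u$ is round.
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:principle} to $\Phi(u)=B(\rho^2)-B(W)$, where $W=\rho^2e^{2u}$. Condition (a) follows from Lemma~\ref{lem:Q} and from the continuity of $B$. Condition (c) holds with
\[
 \Phi'(u)=-2W\Big(r_W+\frac{1+\log W}{4\pi}\Big).
\]
In the situation of (e), $W$ is bounded and $\log W+4\pi r_W$ is constant. The maps $x\mapsto\Gamma(\cdot,x)\in L^{3/2}$ and $x\mapsto\Gamma(\cdot,x)^2\in L^1$ are of class $C^1$, and $\Gamma_W$ maps $L^{3/2}$ to $L^\infty$. So $r_W\in C^1$ by~\eqref{eq:r}. Hence $v_+\in C^1$, which gives (e).

\smallskip
\emph{Condition} (d). Let $\phi$ be the Gaussian field on $S^2$ with covariance $\Gamma$. Since $W-\Delta>0$, the formula for Gaussian integrals~\cite[Chapter 9]{glimmjaffe} gives
\[
 e^{-E(W)/2}=\mathbb E\exp\Big(-\frac12\int(W-1):\!\phi^2\!:\Big).
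\]
The law of $\phi$ is invariant under the reflection. By the Markov property~\cite{dimock}, the restrictions of $\phi$ to the two hemispheres are independent conditionally on the field on the equator. The exponential splits into two factors, one for each hemisphere. Let $h_+$ and $h_-$ be their conditional expectations. Then $e^{-E(W)/2}=\mathbb E(h_+h_-)$ and $e^{-E(W_\pm)/2}=\mathbb E(h_\pm^2)$. The Cauchy--Schwarz inequality gives $2E(W)\ge E(W_+)+E(W_-)$, and (d) follows.

\smallskip
\emph{Condition} (b). By continuity we may take $u$ smooth. We first estimate $E(W+1)$. We have
\[
 E(W+1)=-\int_0^\infty e^{-t}\,\Tr\big(e^{t(\Delta-W)}-e^{t\Delta}+tWe^{t\Delta}\big)\frac{\dd t}t,
\]
as one checks by replacing $W$ with $sW$ and differentiating in $s$. The heat kernel of the sphere is constant on the diagonal, and $\Tr e^{t\Delta}\le t^{-1}+C$. By the Golden--Thompson inequality $\Tr e^{t(\Delta-W)}\le\Tr(e^{t\Delta}e^{-tW})$, we obtain
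\[
 E(W+1)\ge-\int_0^\infty e^{-t}\Big(\frac1t+C\Big)\fint\big(e^{-tW}-1+tW\big)\frac{\dd t}t\ge-\fint(1+W)\log(1+W)-C\fint W.
\]
Now $(1+w)\log(1+w)-w\log w\le1+w$ for $w>0$, and $\fint W=\rho^2$. Therefore
\begin{equation}\label{eq:E1}
 E(W+1)+\fint W\log W\ge-C.
\end{equation}

Let $e_0\le e_1\le\cdots$ be the eigenvalues of $W-\Delta$. Since $e_j\ge\nu_j(0)$ for $j\ge1$,
\begin{equation}\label{eq:E2}
 E(W+1)-E(W)=\int_0^1\Tr(\Gamma_{W+t}-\Gamma)\dd t\le\int_0^1\Big(\frac1{e_0+t}+C\Big)\dd t=\log\Big(1+\frac1{e_0}\Big)+C.
\end{equation}
Let $1<p<2$, and let $f\in H^1$ have mean value $\bar f$. The inequalities of H\"older and Sobolev give
\[
 4\pi\rho^2\bar f^{\,2}\le2\int Wf^2+2\int W(f-\bar f)^2\le2\int Wf^2+C_p\|W\|_{L^p}\int|\nabla f|^2.
\]
With Poincar\'e's inequality this shows that $1+1/e_0\le C_p\|W\|_{L^p}$. Next, $\|W\|_{L^p}\le C\|W\|_{L^2}^{2(1-1/p)}$ by interpolation with $L^1$. Finally $\log\|W\|_{L^2}\le C(1+\int|\nabla u|^2)$, by Onofri's inequality for $2u$ and because $\int u\le0$. We insert these bounds in~\eqref{eq:E2}, use~\eqref{eq:E1}, and take $p$ close to $1$. This gives (b).
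\end{proof}

\section{Proofs of the main results}

We first construct a test sequence. Fix a non-constant smooth function $f$ on $M$. Let $u_n=\sin(nf)+c_n$, with the constant $c_n$ chosen so that $u_n\in\A$. Then $u_n$ is bounded in $L^\infty$, and $L(u_n)\ge cn^2$ for large $n$. By interpolation between $L^2$ and $H^1$ we have $\|e^{u_n}\|_{H^{1/4}}^2\le Cn^{1/2}$. Together with~\eqref{eq:S4} this gives
\begin{equation}\label{eq:test}
 |P_\rho(u_n)|\le Cn^{1/2}=o\big(L(u_n)\big).
\end{equation}
On the sphere $Q_\rho(u_n)$ is bounded, by Lemma~\ref{lem:Q}, because $e^{2u_n}$ stays between two positive constants.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequalities and their equality cases follow from Propositions~\ref{prop:P} and~\ref{prop:Q}, by~\eqref{eq:heat} and its scalar analogue. Along the sequence $u_n$, the left-hand sides of~\eqref{eq:F} and~\eqref{eq:B} are both equal to $(1+o(1))L(u_n)/12\pi$. So the constants are optimal.
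\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $0<s<1$ there is $c_s>0$ such that $t^s=c_s\int_0^\infty(1-e^{-t\rho^2})\rho^{-1-2s}\dd\rho$. From~\eqref{eq:zeta}, \eqref{eq:heat} and Fubini's theorem we get
\[
 \zeta_{\D_u^2}(s)-\zeta_{\D^2}(s)=\frac{c_s}{\Gamma(s)}\int_0^\infty P_\rho(u)\,\rho^{-1-2s}\dd\rho.
\]
The same formula holds for $-\Delta$ with $Q_\rho$. If $g_u$ is not round, then $P_\rho(u)<0<Q_\rho(u)$ for all $\rho>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
By~\eqref{eq:heat},
\[
 I_\beta=(1-\beta)L-12\pi\beta P_\rho,
\]
and by Lemma~\ref{lem:ext} this formula extends $I_\beta$ continuously to $\A$. If $\beta>1$, then $I_\beta(u_n)\to-\infty$ by~\eqref{eq:test}. So let $\beta\le1$.

On the sphere both terms are non-negative and vanish at $u=0$. The description of the minimizers follows from the equality cases in Onofri's inequality and in Proposition~\ref{prop:P}.

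In positive genus we have $K_g\le0$, and $\int u\le0$ on $\A$ by Jensen's inequality. Hence $L(u)\ge\int|\nabla u|^2$, and Lemma~\ref{lem:ext} gives
\[
 I_\beta(u)\ge(1-\beta)\int|\nabla u|^2-C.
\]
So $I_\beta$ is bounded from below. For $\beta<1$ the gradients of a minimizing sequence are bounded in $L^2$. The mean values are then bounded too, by the area constraint and the Moser--Trudinger inequality. Since $P_\rho$ is sequentially weakly continuous, a weak limit of the sequence is a minimizer. By Lemma~\ref{lem:var} it solves~\eqref{eq:EL}, with right-hand side in $L^3$. It therefore belongs to $W^{2,3}\subset C^1$.
\end{proof}

\end{document}
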